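\documentclass[a4paper,11pt]{article}
\usepackage{jheppub}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\vol}{vol}
\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}
\def\cB{\mathcal{B}}\def\cS{\mathcal{S}}\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}\def\cX{\mathcal{X}}
\def\bA{\mathbf{A}}\def\bB{\mathbf{B}}
\def\Zpc{Z_{\rm pert}^{\rm conj}}

\title{\boldmath Resurgence and S-duality of multi-dimensional state integrals in SL(2) Chern-Simons theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\abstract{Gang and Hatsuda conjectured that the $SL(2)$ Chern-Simons expansion around the conjugate hyperbolic connection has a Borel sum invariant under $k\leftrightarrow 1/k$. We prove this for infinitely many cusped and closed hyperbolic 3-manifolds, and for all hyperbolic knots with at most seven crossings. We also prove that the expansion around any non-degenerate saddle point of any ideal triangulation is resurgent.}

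\begin{document}
\maketitle

\section{Introduction and Summary}

Chern-Simons (CS) theory with gauge group $SL(2)$ attaches a divergent series in the inverse level $1/k$ to each flat connection. Borel resummation should turn these series into functions, and resurgence should relate them to one another \cite{GMP}. Both steps require the Borel transform to be continued far beyond its disc of convergence, and this is hard to establish.

On a hyperbolic 3-manifold the smallest classical contribution comes from the conjugate $A^{\rm conj}$ of the geometric connection. Bae, Gang and Lee proposed that the Borel sum $\cS\Zpc$ of its series is the state integral $Z$ \cite{BGL}. Gang and Hatsuda \cite{GH} found numerically, for the figure-eight knot complement and the Thurston manifold, that
\be
\cS\Zpc(k)=Z(k)=\cS\Zpc(1/k),\qquad k>0 .
\label{S}
\ee
They conjectured that this $S$-duality of the Borel sum is general. Resurgence of the series was conjectured by Garoufalidis \cite{Gar}, and detailed predictions appear in \cite{GGM,Wh}.

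Few cases have been proved. A single quantum dilogarithm is resummed in \cite{HO,GK}. The closest earlier work is by Fantini and Wheeler \cite{FW}. They prove resurgence and summability, and determine the Stokes constants, for a family of \emph{one-dimensional} integrals that includes the knots $\mathbf{4_1}$ and $\mathbf{5_2}$. Further work with Andersen and Kontsevich has been announced \cite{Ftalk}. In higher dimension, the results known to us concern asymptotics for real $k$ \cite{BGP,BW}.

Here we treat integrals of any dimension. All manifolds are oriented and of finite volume. An ideal tetrahedron has shapes $z$, $z'=1/(1-z)$ and $z''=1-1/z$. We call it \emph{fat} if $\im z>0$ and
\be
\big|\log|w|\big|<\arg w\qquad\text{for } w=z,z',z''.
\label{fat}
\ee
This holds, for example, if all its dihedral angles are at least $31^\circ$. When we say that \eqref{S} holds, we include the existence of the Borel sum for every $k>0$. Our results are the following.

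\begin{theorem}\label{T1}
Let $M$ be a cusped hyperbolic 3-manifold with a geometric triangulation by fat tetrahedra. Then \eqref{S} holds for $M$, and for every Dehn filling of $M$ whose slopes avoid a finite set on each cusp.
\end{theorem}

\begin{theorem}\label{T2}
Take any ideal triangulation, with or without Dehn filling, and any non-degenerate saddle point of its state integral. The Borel transform of the perturbative series converges near the origin. It continues analytically along every path that, after leaving the origin, avoids a fixed finite union of cosets of $i\pi\Z$.
\end{theorem}

The saddle point of a geometric triangulation is always non-degenerate, and by \cite{Ge} every cusped hyperbolic 3-manifold has such a triangulation. Theorem \ref{T2} therefore gives resurgence for all of them, in particular for all hyperbolic knots.

The third result makes rigorous the reason offered in \cite{GH} for summability, that no flat connection has volume greater than $\vol(M)$. Our proof must also take solutions at infinity into account. Let $D$ be the Bloch-Wigner function and $v_3=1.0149\ldots$ its maximum. Consider sequences of shapes for which the multiplicative gluing equations hold in the limit and at least one $z_j$ tends to $0$, $1$ or $\infty$. Let $V_\infty$ be the supremum of $\limsup\sum_jD(z_j)$ over such sequences, or $-\infty$ if there are none.

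\begin{theorem}\label{T3}
Let $M$ be a cusped hyperbolic 3-manifold with a geometric triangulation by $N$ tetrahedra. If $V_\infty\le\vol(M)$, then \eqref{S} holds. One always has $V_\infty\le(N-2)v_3$.
\end{theorem}

We do not prove \eqref{S} for every hyperbolic 3-manifold. Theorem \ref{T2} gives no growth estimate and no Stokes constants.

Section \ref{sec2} sets up the integrals and their contours. Section \ref{sec3} proves theorem \ref{T1} and gives examples. Section \ref{sec4} proves theorems \ref{T2} and \ref{T3}. The properties of the quantum dilogarithm that we use are collected in appendix \ref{app}. Throughout, $c$ and $C$ are positive constants that may change from line to line.

\section{Perturbation series from ideal triangulations}\label{sec2}

\subsection{State integrals for cusped and closed manifolds}

Fix an ideal triangulation with $N$ tetrahedra and an essential simple curve $\gamma_c$ on each cusp. After one redundant edge per cusp is dropped, the gluing equations for the edges and the $\gamma_c$ read
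\be
\bA\log z+\bB\log z''=i\pi\nu+2X .
\label{NZ}
\ee
The vector $2X$ vanishes in the edge rows and gives the logarithmic holonomies of the $\gamma_c$. The $N\times N$ matrices $\bA,\bB$ are integral, and $\nu\in\bA\Z^N+\bB\Z^N$. After cyclic relabelling of the shapes, $\bB$ is invertible and $Q=\bB^{-1}\bA$ is symmetric \cite{NZ,Ne,DG}.

For $|\arg k|<\pi$ put $b=k^{-1/2}$ and $\hbar=2\pi i/k$. For $r,r'\in\R^N$ define
\be
I(k;r,r')=\int d^Nx\;e^{-i\pi x\cdot Qx+\pi(b^{-1}r+br')\cdot x}\prod_{j=1}^N\Phi_b(x_j).
\label{I}
\ee

\paragraph{The contour.}
As in \cite{AK}, it is fixed by an angle structure. Let $h_b=\frac12\re(b+b^{-1})$. In the strip $|\im x|<h_b$ the function $\Phi_b$ is holomorphic. It is $O(1)$ as $\re x\to-\infty$ and $O(e^{i\pi x^2})$ as $\re x\to+\infty$. Hence the integrand decays exponentially on the plane $\im x=h_b\alpha$ if, componentwise,
\be
0<Q\alpha+\frac{|k|r+r'}{|k|+1}<\alpha<1 .
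\label{adm}
\ee
These conditions are open, and convex in $\alpha$. So $I$ is independent of $\alpha$ and holomorphic in $k$. If $r$ and $r'$ lie in the convex set
\[
\cP=\{r:\ 0<Q\alpha+r<\alpha<1\text{ for some }\alpha\},
\]
then $I$ is defined for all $|\arg k|<\pi$. Since $\Phi_b=\Phi_{1/b}$, we have $I(1/k;r,r')=I(k;r',r)$.

\paragraph{The partition function.}
The state integral of \cite{Dim,DG} is a Gaussian prefactor times an integral of the form \eqref{I}. To see this, write its integration variables as $i\pi+\hbar/2-2\pi bx_j$. Dehn filling along $\gamma_c$ is performed with the kernel \cite{BGL,GRY}
\[
\hbar^{-1}\int dX\,dY\,\sinh Y\,\sinh(kY)\,e^{-2XY/\hbar},
\]
whose Gaussian evaluation sets $2X=\pm2\pi i\pm\hbar$. We take the result, up to a constant, as the definition of $Z$:
\be
\begin{gathered}
Z(k)=\sum_{\sigma,\sigma'}\Big(\prod_{c\text{ filled}}\sigma_c\sigma'_c\Big)\,
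e^{i\pi\mathsf q(b^{-1}+b,\;\sigma b^{-1}+\sigma'b)}\,I(k;r_\sigma,r_{\sigma'}),\\
r_\sigma=\bB^{-1}(\nu+2\sigma)-Q\,(1,\dots,1)^T .
\end{gathered}
\label{Z}
\ee
The vectors $\sigma,\sigma'$ have entries $\pm1$ in the rows of filled cusps and $0$ elsewhere. Without filling there is a single term. The rational quadratic form $\mathsf q$ will not matter. If all $r_\sigma$ lie in $\cP$, exchanging $\sigma$ and $\sigma'$ shows that $Z(1/k)=Z(k)$.

\subsection{Saddle points and tilted contours}

Let $\Omega$ be the complex plane cut along $\pm i[\pi,\infty)$. Continue $\ell(y)=\Li_2(-e^y)$ and $p(y)=-\ell'(y)=\log(1+e^y)$ from $\R$ to $\Omega$. They satisfy
\be
p(y)=y+p(-y),\qquad \ell(y)=-\ell(-y)-\frac{y^2}2-\frac{\pi^2}6 .
\label{inv}
\ee
In the variable $y=2\pi bx$, the integrand of \eqref{I} is $\exp[-kf(y)+\frac12r'\cdot y+\sum_j\rho(y_j,k)]$. Here $\rho=O(1/k)$ is given in \eqref{prod}, and
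\be
f(y)=\frac i{2\pi}\Big[\frac12y\cdot Qy+i\pi r\cdot y+\sum_j\ell(y_j)\Big],\qquad
\nabla f=\frac i{2\pi}\big[Qy+i\pi r-p(y)\big].
\label{f}
\ee
The shapes are $z_j=-e^{-y_j}$. From $\im\ell(y)=-D(z)-\re y\,\im p(y)$ we get
\be
\re f=\frac1{2\pi}\sum_jD(z_j)+\re y\cdot\re\nabla f .
\label{vol}
\ee

\paragraph{The perturbative series.}
At a non-degenerate saddle point $y_*\in\Omega^N$, with $f_*=f(y_*)$, formal Gaussian integration gives a series. The series, its Borel transform and its Borel sum are
\be
I_{\rm pert}=e^{-kf_*}\sum_{n\ge0}\frac{a_n}{k^n},\qquad
\cB(\zeta)=\sum_{n\ge0}\frac{a_n}{n!}\zeta^n,\qquad
\cS I_{\rm pert}=e^{-kf_*}k\int_0^\infty e^{-k\zeta}\cB(\zeta)\,d\zeta .
\ee

A solution of \eqref{NZ} with $X=i\pi\sigma$ and all $\im z_j>0$ gives a saddle point for $r=r_\sigma$, with $y_*=i\pi-\log z$ and $p(y_*)=\log z''$. The real part of its Hessian is $\frac1{2\pi}{\rm diag}(\im z'_j)>0$, so it is non-degenerate. We orient the Gaussian integral along $y_*+\R^N$. The choice $\alpha=\im y_*/\pi$ shows that $r_\sigma\in\cP$.

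We obtain $\Zpc$ from \eqref{Z} by replacing each $I$ with its expansion at this saddle point. For knots this is the series of \cite{DG}, whose topological invariance is proved in \cite{GSW}. For fillings it is the sum over Weyl-related saddle points used in \cite{GRY,GH}.

The prefactors in \eqref{Z} have the form $e^{c_1k+c_0+c_{-1}/k}$. Multiplication by $e^{c_{-1}/k}$ acts on $\cB$ by convolution with an entire function of order $1/2$. This affects neither analytic continuation nor summability. To prove \eqref{S} it is therefore enough to show that $\cS I_{\rm pert}=I$ for each term.

\paragraph{Complex $k$.}
Put $\phi=\frac12\arg k$ and $\tau=\tan\phi$. In the variable $y$ the contours are the tilted planes
\be
\Gamma_\theta:\quad y=i\theta+(1-i\tau)\xi,\quad\xi\in\R^N,\qquad\text{with}\quad
\alpha=\frac{|k|}{|k|+1}\,\frac\theta\pi .
\ee
Condition \eqref{adm} holds for large $|k|$ provided
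\be
0<\chi_j<\theta_j<\pi,\qquad \chi:=Q\theta+\pi r .
\label{adm2}
\ee
We have $e^{2i\phi}(1-i\tau)=1+i\tau$ and $\im[(1+i\tau)y]=\theta$. So \eqref{f} gives
\be
\frac{\partial}{\partial\xi_j}\re\big(e^{2i\phi}f\big)=\frac{\beta_{\theta_j}(\xi_j)-\chi_j}{2\pi},\qquad
\beta_\theta(\xi):=\im\big[(1+i\tau)\,p\big(i\theta+(1-i\tau)\xi\big)\big].
\label{sep}
\ee
The variables have separated, whatever $Q$ is. By \eqref{inv}, $\beta_\theta$ tends to $0$ at $-\infty$ and to $\theta$ at $+\infty$. Thus \eqref{adm2} implies, locally uniformly in $(\theta,\tau)$,
\be
\re\big(e^{2i\phi}f\big)\ge c|\xi|-C\qquad\text{on }\Gamma_\theta .
\label{lin}
\ee

\section{Resummation and $S$-duality for fat triangulations}\label{sec3}

\subsection{A criterion for Borel summability}

As in \cite{FW}, we use Nevanlinna's theorem, here in the form of \cite{Sok}. Let $W$ be holomorphic for $\re k>\kappa>0$, and suppose that in this half-plane
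\be
\Big|W(k)-\sum_{n<K}a_nk^{-n}\Big|\le C^{K+1}K!\,|k|^{-K}\qquad\text{for all }K\ge0 .
\label{gev}
\ee
Then $\sum a_n\zeta^n/n!$ converges near $0$ and continues along $\R_+$, and the Borel sum converges to $W(k)$ for $\re k>\kappa$. We call \eqref{gev} a Gevrey expansion. Such expansions are preserved by products and exponentials \cite{MS}, and by adding terms of size $O(e^{-c|k|})$.

The half-plane corresponds to $|\tau|\le1$. We will show that, throughout this range, the saddle point dominates the tilted plane passing through it.

\subsection{An inequality for one tetrahedron}

For $\tau=0$ the next lemma is the convexity used in \cite{BGP,BW}. For $\tau\ne0$ convexity fails, because $\beta_\theta$ oscillates.

\begin{lemma}\label{L1}
Let $|\tau|\le1$, $0<\theta<\pi$ and $\beta=\beta_\theta$. Suppose that $0<\theta-\tau\xi_*<\pi$ and $0<\beta(\xi_*)<\theta$. Then $H(\xi)=\int_{\xi_*}^\xi(\beta-\beta(\xi_*))$ is positive for all $\xi\ne\xi_*$, and $H''(\xi_*)>0$.
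\end{lemma}

\begin{proof}
We have $\beta'=(1+\tau^2)\im\frac{e^y}{1+e^y}$. This is positive on the interval $J$ of those $\xi$ with $0<\im y<\pi$, which contains $0$ and $\xi_*$. The claim follows on the closure of $J$, and we may assume $\tau\neq0$.

The reflection $y\mapsto-\bar y$ sends $(\tau,\xi,\beta)$ to $(-\tau,-\xi,\theta-\beta)$, by \eqref{inv}. It is therefore enough to treat $\xi=\xi_0-u$, where $u>0$ and $\xi_0<0$ is the left end of $J$. At $\xi_0$ we have $e^y=-({\rm sgn}\,\tau)e^{\xi_0}$. Put $t=|\tau|$. Expanding $\log(1+e^y)$ in powers of $e^y$ gives
\be
-\int_{\xi_0-u}^{\xi_0}\beta=\sum_{n\ge1}({\rm sgn}\,\tau)^{n+1}e^{n\xi_0}\frac{G(nu)}{n^2},\qquad
G(v)=\int_0^ve^{-s}(\sin ts+t\cos ts)\,ds .
\label{ser}
\ee
For $v>0$,
\[
(1+t^2)e^vG(v)=2t(e^v-\cos tv)-(1-t^2)\sin tv\ \ge\ (1+t^2)tv+tv^2 .
\]
Hence $e^vG\ge t(v+v^2/2)$, while $e^vvG'\le t(v+v^2)$. So $G>0$ and $vG'\le2G$, which means that $G(v)/v^2$ is positive and non-increasing.

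The series \eqref{ser} thus has positive terms, or alternates with decreasing terms and a positive first term. In both cases its sum is positive. Therefore
\[
H(\xi)=H(\xi_0)+u\,\beta(\xi_*)-\int_{\xi_0-u}^{\xi_0}\beta>0 .\qedhere
\]
\end{proof}

\subsection{Resumming the series}\label{sec33}

\begin{proposition}\label{P1}
Let $Q$ be any real symmetric matrix. Suppose that $f$ has a saddle point $y_*=i\pi-\log z$ with all $z_j$ fat, and that $r'\in\cP$. Then $\cS I_{\rm pert}=I$ for $\re k>0$.
\end{proposition}

\begin{proof}
We prove \eqref{gev} for $W=e^{kf_*}I$. All estimates are uniform for $|\tau|\le1$, by compactness.

\emph{Localization.} The plane $\Gamma_\theta$ passes through $y_*$ when $\theta=\im y_*+\tau\re y_*$. The saddle point equation then gives $\chi_j=\beta_{\theta_j}(\xi_{*j})$ and
\[
\pi-\theta_j=\arg z_j+\tau\log|z_j|,\quad
\theta_j-\chi_j=\arg z'_j+\tau\log|z'_j|,\quad
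\chi_j=\arg z''_j+\tau\log|z''_j| .
\]
All three are positive by \eqref{fat}, so \eqref{adm2} holds. From \eqref{sep}, \eqref{lin} and lemma \ref{L1},
\be
\re\big[e^{2i\phi}(f-f_*)\big]\ge c\min\big(|y-y_*|^2,\,|y-y_*|\big)\qquad\text{on }\Gamma_\theta .
\label{dom}
\ee
By \eqref{rhogev}, $\rho$ is bounded on $\Gamma_\theta$. For large $|k|$, the complement of a fixed neighbourhood of $y_*$ therefore contributes $O(e^{-c|k|})$ to $W$.

\emph{Straightening the contour.} Choose holomorphic Morse coordinates with $f=f_*+u\cdot u$, and put $u'=e^{i\phi}u$. By \eqref{dom} we have $|\re u'|^2-|\im u'|^2\ge c|u'|^2$ on the contour near $y_*$. The contour is thus a graph over a ball $|\re u'|\le\varrho$, with $\varrho$ small compared with the size of the chart.

Scaling $\im u'$ down to zero does not decrease $\re(u'\cdot u')$, so the boundary of the graph sweeps out a contribution $O(e^{-c|k|})$. Hence
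\[
W=k^{N/2}\int_{u\in e^{-i\phi}\R^N,\ |u|\le\varrho}e^{-|k||u|^2}A(u,k)\,d^Nu+O(e^{-c|k|}).
\]
By \eqref{rhogev}, the amplitude has a Gevrey expansion $\sum A_n(u)k^{-n}$, uniformly on the complex ball $|u|\le2\varrho$.

\emph{The remainder.} Truncate this expansion at $n<K$, and replace $A_n$ by its Taylor polynomial of degree less than $2(K-n)$. By Cauchy's inequalities, the error for $|u|\le\varrho$ is at most
\[
C^{K+1}\sum_{n\le K}n!\,|k|^{-n}|u|^{2(K-n)} .
\]
The same expression bounds the truncated sum for $|u|\ge\varrho$, so we may integrate that sum over all of $e^{-i\phi}\R^N$. This produces $\sum_{n<K}a_nk^{-n}$. The error is controlled by
\[
|k|^{N/2}\int_{\R^N}e^{-|k||u|^2}|u|^{2j}d^Nu\le C^{j+1}j!\,|k|^{-j},\qquad n!\,(K-n)!\le K! .
\]
This proves \eqref{gev} for $\re k\ge0$ and $|k|$ large.

Since $r,r'\in\cP$, the function $W$ is holomorphic on the whole cut plane. For any $\kappa>0$, enlarging $C$ extends \eqref{gev} to the remaining compact part of $\re k\ge\kappa$. Nevanlinna's theorem completes the proof.
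\end{proof}

\begin{proof}[Proof of theorem \ref{T1}]
Without filling, apply proposition \ref{P1} to the single term of \eqref{Z}. With filling, Thurston's Dehn surgery theorem \cite{NZ} provides a solution of \eqref{NZ} with $X=i\pi\sigma$ for each $\sigma$. These solutions tend to the complete one as the slopes tend to infinity. Fatness is an open condition and is unchanged by relabelling. So for long enough slopes proposition \ref{P1} applies to every term of \eqref{Z}.
\end{proof}

\subsection{Examples}

Let $\vartheta=\arg w$ be a dihedral angle. By the sine rule, $|\log|w||=\int_{\vartheta'}^{\vartheta'+\vartheta}\cot s\,ds$, where $\vartheta'$ is one of the other two angles. The mean of $\cot s$ on this interval decreases in both $\vartheta$ and $\vartheta'$. For $\vartheta=\vartheta'=31^\circ$ the integral is $\log(2\cos31^\circ)<0.540$, while $\vartheta>0.541$. Angles of at least $31^\circ$ therefore imply \eqref{fat}.

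\paragraph{Cusped manifolds.}
Theorem \ref{T1} applies to every manifold glued from regular ideal tetrahedra or regular ideal octahedra. Indeed, an octahedron splits into four tetrahedra with angles $(90^\circ,45^\circ,45^\circ)$. Examples are the complements of the figure-eight knot, the Whitehead link and the Borromean rings, and all their finite covers. Every closed oriented 3-manifold is a cover of $S^3$ branched over the figure-eight knot \cite{HLM}. Hence each one contains a hyperbolic link whose complement satisfies \eqref{S}.

\paragraph{Closed manifolds.}
Filling these examples gives \eqref{S} for closed manifolds of arbitrarily large volume, and for all but finitely many surgeries on the figure-eight knot. The one-dimensional integral used in \cite{GH} for the Thurston manifold has $Q=-3$ and $r=r'=2$. The saddle point quoted there has $\im y_*=1.806\ldots$, which gives angles close to $76.5^\circ$, $54^\circ$ and $49.5^\circ$. So both examples of \cite{GH} are cases of proposition \ref{P1}.

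\section{Resurgence for general triangulations}\label{sec4}

For thin tetrahedra the tilted planes no longer suffice. We use instead the classical description of a Borel transform as a period of vanishing cycles \cite{Pham}, and transport the cycles with a lower bound on the gradient, as in \cite{Br}. Two things stand in the way: $f$ has branch points, and critical points can escape to infinity. In this section $Q$ and $r$ are rational, as they are for any triangulation.

\subsection{Critical values, including those at infinity}

By a \emph{branch} we mean a function $f+n\cdot y+i\pi n_0$ with $n\in\Z^N$ and $n_0\in\Z$. By \eqref{inv}, continuation across a cut changes $\ell$ by $\pm(2\pi imy+2\pi^2m^2)$ with $m\in\Z$, so it permutes the branches. Translations of $y$ by $2\pi iq\Z^N$ also permute them, where $q$ is a common denominator of $Q$ and $r$.

\begin{lemma}\label{L2}
Consider a sequence of branches and of points of $\Omega^N$ at which their gradients tend to zero. Along a subsequence, the values converge modulo $i\pi\Z$ to a number $\omega$ with $2\pi\re\omega=\lim\sum_jD(z_j)$. The set $\cK$ of all such limits is a finite union of cosets of $i\pi\Z$.
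\end{lemma}

\begin{proof}
After a small perturbation and a translation, we may assume $\re y_j\neq0$ and $|\im y_j|\le\pi q$. In this region $\re\nabla f$ is bounded, so only finitely many $n$ can occur. Pass to a subsequence on which $n$ and the signs of $\re y_j$ are fixed, and absorb $n$ into $r$.

We may also assume that each $y_j$ either converges to a point with $e^{y_j}\ne-1$, or degenerates in one of three ways. In the degenerate cases replace $\ell(y_j)$ as follows:
\[
\begin{array}{ll}
\re y_j\to-\infty:&\quad 0,\\
\re y_j\to+\infty:&\quad -y_j^2/2-\pi^2/6,\\
y_j\to y_j^0\in i\pi(2\Z+1):&\quad \ell(y_j^0)-p_j\,(y_j-y_j^0).
\end{array}
\]
Here $\ell(y_j^0)$ is a one-sided limit, and it is real. The $p_j$ are new independent variables, which take the values $p(y_j)$ along the sequence. The resulting function $f^\infty$ belongs to a finite list. Along the sequence, $f^\infty-f\to0$ and $\nabla f^\infty\to0$.

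Let $\mathbf x$ collect the degenerate $y_j$ and the $p_j$, and let $\mathbf y$ collect the other $y_j$. Then $\nabla f^\infty=\Lambda\mathbf x+\mathbf c(\mathbf y)$ with a constant matrix $\Lambda$. The derivative of $f^\infty$ along a vector in $\ker\Lambda$ has zero gradient, so it is constant. It tends to zero, so it vanishes. We may therefore project $\mathbf x$ to a complement of $\ker\Lambda$ without changing $f^\infty$ or its gradient.

Since $\Lambda\mathbf x$ converges, the projected sequence converges, and its limit is a critical point of $f^\infty$. Let $\omega$ be the critical value. Identity \eqref{vol} also holds for $f^\infty$, with the sum restricted to the non-degenerate $j$. This gives the formula for $\re\omega$, because $D$ tends to zero at $0$, $1$ and $\infty$.

Finally, the critical set of each $f^\infty$ is cut out by linear equations in $\mathbf x$, $\mathbf y$ and $p(\mathbf y)$, with $\im\mathbf y$ bounded. It is thus definable in the o-minimal structure $\R_{\rm an,exp}$, and so it is a finite union of connected $C^1$ manifolds \cite{DM}. The function $f^\infty$ is constant on each of them.
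\end{proof}

\subsection{Removing the branch points}

By \eqref{prod}, the quantum dilogarithm is a product of Gamma functions, one for each branch point. We write the first $2L$ of them as Euler and Hankel integrals. Put
\[
s^\pm_m(y)=m+\frac12\pm\frac{iy}{2\pi},\qquad g(s,t)=e^t-st+s\log s-s,
\]
and introduce the enlarged action
\be
F(y,t)=f(y)+\sum_{j=1}^N\sum_{m=0}^{L-1}\Big[g\big(s^+_m(y_j),t^+_{jm}\big)-g\big(s^-_m(y_j),t^-_{jm}\big)\Big].
\ee
Its derivatives are
\be
\frac{\partial F}{\partial t^\pm_{jm}}=\pm\big(e^{t^\pm_{jm}}-s^\pm_m\big),\qquad
\frac{\partial F}{\partial y_j}=\frac{\partial f}{\partial y_j}+\frac i{2\pi}\sum_{m,\pm}\big(\log s^\pm_m-t^\pm_{jm}\big).
\label{dF}
\ee
The logarithms cancel the singularities of $p(y_j)$. Hence $F$ extends to a single-valued holomorphic function of $w=(y,t)$ on
\[
\cX_L=\{|y_j|<\pi L\text{ for all }j\}\times\C^{2NL}.
\]
If $N$ is odd we add one decoupled Gaussian variable, so that the dimension is an even number $2d$. We will need to choose $L$ last, so the next bound has to be uniform in $L$.

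\begin{lemma}\label{L3}
For every $\delta>0$ there is an $\epsilon>0$, independent of $L$, such that the Euclidean norm $|\nabla F|$ is at least $\epsilon$ wherever ${\rm dist}(F,\cK)\ge\delta$.
\end{lemma}

\begin{proof}
Suppose $|\nabla F|<\epsilon$ at some point, with $\epsilon$ small. By continuity we may assume $y\in\Omega^N$. We will find a branch whose gradient at some point is $O(\epsilon)$ and whose value there is $F+O(\epsilon^2)$, with constants independent of $L$. The claim then follows from lemma \ref{L2}.

For fixed $j$, the numbers $s^+_m$ and $-s^-_m$ are distinct elements of one coset of $\Z$. So at most one of them has $|s|<1/4$, and $\sum|s|^{-2}\le C$ over the others. For those others, \eqref{dF} gives
\[
t=\log s+2\pi in+\vartheta,\qquad|\vartheta|\le\frac{2|e^t-s|}{|s|},\qquad
g=s(e^\vartheta-1-\vartheta)-2\pi ins ,
\]
with $n\in\Z$. We have $\sum|s||\vartheta|^2=O(\epsilon^2)$, and the Cauchy-Schwarz inequality gives $\sum|\vartheta|=O(\epsilon)$. Replace these terms $g$ by $-2\pi ins$. This changes the value by $O(\epsilon^2)$ and the $y$-gradient by $O(\epsilon)$. The new terms lie in $\Z y_j+i\pi\Z$.

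For each $j$ there remains at most one pair $(s,t)$, and it has $|s|<1/4$. Move that $y_j$ by at most $2\pi\epsilon$ so that $s=e^t$. The second derivatives involved are bounded, since $(p-\log s)'$ is bounded for $|s|\le1/2$. So the gradient stays $O(\epsilon)$ and the value changes by $O(\epsilon^2)$. Now $t\in\log s+2\pi i\Z$ for every pair, and the value and $y$-gradient are those of a branch. If the new point lies on a cut, perturb it slightly.
\end{proof}

\subsection{Continuation of the Borel transform}

By \eqref{prod} and \eqref{EH}, the integrand of $I$ becomes $k^de^{-kF(w)}a(w,k)\,dw$, where
\be
a(w,k)={\rm const}\cdot\exp\Big[\frac12r'\cdot y+\frac12\sum t^\pm_{jm}+\sum_j\rho_L(y_j,k)\Big]
=k\int_0^\infty e^{-k\zeta'}\hat a(w,\zeta')\,d\zeta' .
\label{amp}
\ee
Here $\rho_L$ is the part of $\rho$ left after removing the terms with $m<L$. By appendix \ref{app}, $\hat a$ is holomorphic on $\cX_L\times\{|\zeta'|<L\}$. It grows at most exponentially for $\zeta'\in\R_+$, locally uniformly in $w$.

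\begin{proof}[Proof of theorem \ref{T2}]
Let $u$ be Morse coordinates for $f$ at $y_*$, and define coordinates $v$ near $t=\log s$ by $\pm g(s,t)=v^2$. Then $F=f_*+u\cdot u+v\cdot v$. Since the $|s^\pm_m|$ are bounded below near $y_*$, this chart contains a ball whose radius does not depend on $L$.

The formal $v$-integrals reproduce the Stirling series in \eqref{prod}. Hence $I_{\rm pert}$ is the formal Gaussian integral of $k^de^{-kF}a$, for every large $L$. For small $\eta$, let $\Sigma_\eta\subset\{F=f_*+\eta\}$ be $\sqrt\eta$ times the real unit sphere in the coordinates $(u,v)$, and put
\[
P(\eta,\zeta')=\int_{\Sigma_\eta}\hat a(w,\zeta')\,\frac{dw}{dF}.
\]
This function is holomorphic near $\eta=0$ and divisible by $\eta^{d-1}$. A term $\eta^i\zeta'^j/(i!\,j!)$ of $P$ contributes $k^{d-1-i-j}$ to the series. Therefore
\be
\cB(\zeta)=\frac{\partial^d}{\partial\zeta^d}\int_0^\zeta P(\eta,\zeta-\eta)\,d\eta ,
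\label{period}
\ee
and $\cB$ converges near $0$.

Now take a path of length $\lambda$ that starts at $0$ and afterwards avoids $\cK-f_*$. Beyond a short initial piece, it stays at some distance $\delta>0$ from this set. Transport $\Sigma_\eta$ along it by the flow
\be
\dot w=\dot\eta\,\frac{\overline{\nabla F}}{|\nabla F|^2},
\label{flow}
\ee
for which $\dot F=\dot\eta$. By lemma \ref{L3}, no point moves further than $\lambda/\epsilon$. Since $\epsilon$ is independent of $L$, we can choose $L>\lambda$ so large that the flow stays in $\cX_L$.

We obtain a continuous family of compact cycles in the smooth parts of the fibres of $F$. By Leray's residue formula their periods are holomorphic in $\eta$. So $P$ continues along the path, for all $|\zeta'|<L$. Since $|\zeta-\eta|\le\lambda<L$, formula \eqref{period} continues $\cB$ along the path.
\end{proof}

\subsection{$S$-duality from the volume inequality}

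We now prove theorem \ref{T3}. There is no filling, $y_*$ is the complete structure, and $2\pi\re f_*=\vol(M)$ by \eqref{vol}. Put $W=e^{kf_*}I$.

\paragraph{No critical value lies to the right of $f_*$.}
Along a sequence as in lemma \ref{L2}, suitable logarithms of the shapes satisfy \eqref{NZ} with $X=0$ in the limit. They then also satisfy the dropped edge equations, which are linear consequences of \eqref{NZ}. So all multiplicative gluing equations hold in the limit.

If some shape degenerates, then $\lim\sum D(z_j)\le V_\infty\le\vol(M)$. Otherwise the limit is a solution in $(\C\setminus\{0,1\})^N$. For such a solution $\sum D(z_j)$ is the volume of its holonomy representation, which is at most $\vol(M)$ \cite{Fr}. Hence
\be
\re\omega\le\re f_*\qquad\text{for all }\omega\in\cK .
\label{left}
\ee
In particular $\cB$ is holomorphic for $\re\zeta>0$.

\paragraph{Comparison to all exponential orders.}
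We claim that for every $R>0$, as $k\to+\infty$,
\be
W(k)=k\int_0^Re^{-k\zeta}\cB(\zeta)\,d\zeta+O\big(k^{C}e^{-kR}\big),
\label{trunc}
\ee
with constants depending on $R$. It suffices to treat large $R$.

On the contour $y_*+\R^N$, the function $\re f$ is strictly convex and satisfies \eqref{lin}. Straighten the contour near $y_*$ as in section \ref{sec33}. It then consists of a real ball $|u|^2\le\delta$ and a part on which $\re(f-f_*)\ge\delta$, for some $\delta>0$. Within the allowed error, cut it down to a compact chain with $\re(f-f_*)\ge R$ on its boundary.

Take $\epsilon$ from lemma \ref{L3}. Choose $L>R$ such that $\pi L$ exceeds $R/\epsilon$ plus the maximum of $|y|$ on the chain. On the chain $|\im y_j|<\pi$, so $\re s^\pm_m>0$. We can thus insert \eqref{EH}, and discard the region $|v|^2>R$ within the allowed error.

The result is a compact chain in $\cX_L$. It consists of the real ball $|u|^2+|v|^2\le\delta$ and a chain $\Gamma'$ on which $\re(F-f_*)\ge\delta$. The boundary of $\Gamma'$ consists of $-\Sigma_\delta$ and a part with $\re(F-f_*)\ge R$.

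Apply \eqref{flow} to $\Gamma'$, with $\dot\eta=1$, for time $R$. By \eqref{left} and lemma \ref{L3} the flow stays in $\cX_L$. The sphere $\Sigma_\delta$ sweeps out the cycles $\Sigma_\eta$. The image of $\Gamma'$, and the chain swept out by the rest of its boundary, lie in $\re(F-f_*)\ge R$. Stokes' theorem and \eqref{amp} give
\[
W=k^{d+1}\int_0^Rd\eta\int_0^\infty d\zeta'\,e^{-k(\eta+\zeta')}P(\eta,\zeta')+O\big(k^Ce^{-kR}\big).
\]
Discard the region $\eta+\zeta'>R$ and integrate by parts $d$ times in $\zeta=\eta+\zeta'$. There are no boundary terms at $0$, because the integral in \eqref{period} is $O(\zeta^d)$. This proves \eqref{trunc}.

\paragraph{Exact equality.}
The choice $\theta=\im y_*$ satisfies \eqref{adm2} for every $\tau$. So \eqref{lin} and \eqref{rhogev} give
\be
|W(k)|\le Ce^{C|k|}\qquad\text{for }|\arg k|\le2\pi/3,\quad|k|\ge1 .
\label{type}
\ee
Fix $\kappa>0$, and for $\re\zeta<0$ define
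\[
U(\zeta)=\int_\kappa^\infty W(k)\,e^{(k-\kappa)\zeta}\,\frac{dk}k .
\]
By \eqref{trunc}, the function $U(\zeta)-\int_0^R\cB(\eta)e^{-\kappa\eta}(\eta-\zeta)^{-1}d\eta$ is holomorphic for $\re\zeta<R$. As $R$ is arbitrary, $U$ extends to $\C\setminus[0,\infty)$. It has at most a logarithmic singularity at $0$, and its jump across the cut is $2\pi i\,\cB(\eta)e^{-\kappa\eta}$.

By \eqref{type} we may rotate the ray of integration to $\kappa+e^{i\vartheta}\R_+$ with $|\vartheta|\le2\pi/3$. For $0\le\arg\zeta\le2\pi$, take the allowed $\vartheta$ nearest to $\pi-\arg\zeta$. Then $\re(e^{i\vartheta}\zeta)\le-|\zeta|/2$. Hence $U=O(1/|\zeta|)$ at infinity, uniformly up to both sides of the cut.

The jump is therefore $O(1/\eta)$, so the Borel sum converges for $k>\kappa$. Cauchy's formula on a keyhole contour gives
\[
U(\zeta)=\int_0^\infty\frac{\cB(\eta)e^{-\kappa\eta}}{\eta-\zeta}\,d\eta .
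\]
The right side is what one gets on replacing $W$ by $e^{kf_*}\cS I_{\rm pert}$ in the definition of $U$. The Laplace transform is injective, so $I=\cS I_{\rm pert}$ for $k>\kappa$. Since $\kappa$ is arbitrary, \eqref{S} follows.

\paragraph{The bound on $V_\infty$.}
It is enough to show that a single tetrahedron $j$ cannot degenerate alone. Suppose it does. Rescaling $(\log|z|,\log|z''|)$ and passing to the limit gives vectors $e,e''$, supported at $j$, with $e''=-Qe$. Up to a factor, $(e_j,e_j'')$ is $(0,1)$, $(1,0)$ or $(1,-1)$.

Let $\vartheta,\vartheta''$ be the arguments of the geometric shapes $z,z''$, and write $\nu=\bA n+\bB n''$ with integer vectors $n,n''$. The imaginary part of \eqref{NZ} says that $\vartheta''-\pi n''=-Q(\vartheta-\pi n)$. As $Q$ is symmetric,
\[
e\cdot(\vartheta''-\pi n'')=e''\cdot(\vartheta-\pi n).
\]
So one of $\vartheta_j$, $\vartheta_j''$ and $\vartheta_j+\vartheta_j''$ lies in $\pi\Z$, which is impossible when $\im z_j>0$. At least two tetrahedra degenerate, and $V_\infty\le(N-2)v_3$. This completes the proof of theorem \ref{T3}.\qed

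\paragraph{Small manifolds and knots.}
An orientable cusped hyperbolic 3-manifold has volume at least $2v_3$ \cite{CM}. Hence \eqref{S} holds for every geometric triangulation with $N\le4$. For knots, the census of geometric triangulations \cite{census} gives the following bounds.
\begin{center}
\begin{tabular}{lccc}\hline
knots & $N$ & $\vol$ & $(N-2)v_3$\\\hline
$\mathbf{4_1},\mathbf{5_2},\mathbf{6_1},\mathbf{7_2}$ & $\le4$ & $\ge2v_3$ & $\le2v_3$\\
$\mathbf{6_2},\mathbf{6_3},\mathbf{7_3},\mathbf{7_4}$ & $\le6$ & $>4.4$ & $<4.06$\\
$\mathbf{7_5},\mathbf{7_6},\mathbf{7_7}$ & $\le8$ & $>6.4$ & $<6.09$\\\hline
\end{tabular}
\end{center}
So \eqref{S} holds for all hyperbolic knots with at most seven crossings. For a general geometric triangulation of a cusped manifold, \eqref{S} can fail only if some tetrahedron is not fat and some solution at infinity has volume greater than $\vol(M)$. That case remains open.

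\appendix
\section{Quantum dilogarithm and Gamma functions}\label{app}

For $\re b>0$ and $|\im x|<h_b$, Faddeev's function is
\[
\Phi_b(x)=\exp\int_{\R+i0}\frac{e^{-2ixt}}{4\sinh(bt)\sinh(t/b)}\frac{dt}t .
\]
We also use Binet's formula, valid for $\re w>0$:
\be
\mu(w):=\log\frac{\Gamma(w+\frac12)}{\sqrt{2\pi}\,w^we^{-w}}=\int_0^\infty e^{-w\lambda}\varphi(\lambda)\,d\lambda,\qquad
\varphi(\lambda)=\frac1{2\lambda\sinh(\lambda/2)}-\frac1{\lambda^2}.
\label{binet}
\ee

\paragraph{Product formula.}
The following is a version of Shintani's product \cite{Shi}. Related formulas and estimates are in \cite{GK,FW}. For $y\in i(-\pi,\pi)+(1-i\tau)\R$,
\be
\log\Phi_b\Big(\frac y{2\pi b}\Big)=\frac{k\,\ell(y)}{2\pi i}+\rho(y,k),\qquad
\rho=\frac{i\pi}{24k}+\sum_{m\ge0}\big[\mu(ks^+_m)-\mu(ks^-_m)\big].
\label{prod}
\ee
To prove it, take $k>0$. The substitution $bt=\lambda/2$ turns the left side into
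\[
\int_{\R+i0}\frac{e^{-iky\lambda/2\pi}}{2\sinh(k\lambda/2)}\Big(\frac1{\lambda^2}+\varphi(\lambda)\Big)d\lambda .
\]
The first term gives $k\ell(y)/2\pi i$, by summing residues when $\re y<0$. The second has a simple pole at $0$ with residue $-1/(24k)$, so it equals $i\pi/(24k)$ plus a principal value. Fold the principal value onto $\lambda>0$ and expand $1/\sinh$ geometrically. By \eqref{binet} this gives the sum. The estimates below justify analytic continuation in $k$.

\paragraph{Gevrey expansion.}
Let $|\phi|\le\pi/3$ and $|k|\ge1$. Let $y\in i\theta+(1-i\tau)\R$, with $\theta$ in a compact subset of $(-\pi,\pi)$. Then
\[
\re\big(e^{i\phi}s^\pm_m\big)=\Big(m+\frac12\mp\frac\theta{2\pi}\Big)\cos\phi\ge c\,(m+1).
\]
So $|s^\pm_m|\ge c(m+1)$ and $|\arg(ks_m^\pm)|\le5\pi/6$. In this sector the Stirling series of $\mu(w)$, truncated before the power $w^{-K}$, has remainder at most $C^{K+1}K!\,|w|^{-K}$. This follows by rotating the contour in \eqref{binet}.

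For $K\ge2$ these remainders are summable over $m$. The terms of order $1/k$ in the sum add up to $\frac{i\pi}{24k}\tanh\frac y2$, and $\tanh\frac y2$ is bounded on these lines. Hence, uniformly and for all $K\ge0$,
\be
\Big|\rho(y,k)-\sum_{1\le n<K}\rho^{(n)}(y)\,k^{-n}\Big|\le C^{K+1}K!\,|k|^{-K}.
\label{rhogev}
\ee

\paragraph{Euler and Hankel integrals.}
For $k>0$ and $\re s>0$, the standard integrals for $\Gamma$ and $1/\Gamma$, with integration variable $ke^t$, read
\be
e^{\pm\mu(ks)}=c_\pm\sqrt{\frac k{2\pi}}\int e^{\mp kg(s,t)}\,e^{t/2}\,dt,\qquad c_+=1,\quad c_-=-i .
\label{EH}
\ee
The contours can be taken to be the steepest descent paths $\pm g(s,t)=v^2$, $v\in\R$, through $t=\log s$ (compare \cite{Boyd}). These paths depend analytically on $s$, because the other critical values $2\pi ins$ of $g$ are not real.

\paragraph{The tail of the product.}
Let $|y|<\pi L$ and $m\ge L$. Both $s_m^\pm$ lie in the disc $|s-m-\frac12|<L/2$, where $|\arg s|<\pi/6$ and $|s|>m/2$. By \eqref{binet}, $\rho_L=\int_0^\infty e^{-k\zeta}\hat\rho_L\,d\zeta$ with
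\[
\hat\rho_L(y,\zeta)=\frac{i\pi}{24}+\sum_{m\ge L}\Big[\frac{\varphi(\zeta/s^+_m)}{s^+_m}-\frac{\varphi(\zeta/s^-_m)}{s^-_m}\Big].
\]
If $|\zeta|<L$ or $\zeta>0$, the $s$-derivative of $\varphi(\zeta/s)/s$ on that disc is $O(m^{-2})$. So the $m$-th term is $O(L/m^2)$. Thus $\hat\rho_L$ is bounded for these $\zeta$, and holomorphic for $|\zeta|<L$.

The $n$-th convolution power of $\sum_j\hat\rho_L(y_j,\zeta)$ is then at most $C^n|\zeta|^{n-1}/(n-1)!$ in modulus. Summing the exponential series gives \eqref{amp}, with the stated properties of $\hat a$.

\end{document}
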